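# Planar random-cluster model: exceptional times of the critical dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the critical random-cluster model on $\mathbb Z^2$. At a fixed time it has no infinite cluster. We prove that, for every cluster-weight $q$ in an interval $[1,q_0]$ with $q_0>1$, there is almost surely a dense set of *exceptional times* at which an infinite cluster exists. This was known only for Bernoulli percolation ($q=1$), where edges evolve independently.

We also show that the response of crossing events to the dynamics depends on $q$. For $q$ near $1$, they lose almost all of their correlation in a time that vanishes polynomially with the scale. For $2<q<4$, they are *not noise sensitive*, although they have polynomially many pivotal edges.

## 1 Introduction

### 1.1 Motivation

Häggström, Peres and Steif [HPS97] asked whether critical planar percolation, when its edges are resampled at unit rate, has exceptional times with an infinite cluster. Building on the noise sensitivity theory of [BKS99], Schramm and Steif [SSt10] showed that it does on the triangular lattice. Garban, Pete and Schramm [GPS10] did so on $\mathbb Z^2$, and Tassion and Vanneuville [TV23] found a non-spectral approach. All of these proofs use the independence of the edges.

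For the random-cluster model, Garban and Pete predicted exceptional times for $q$ below about $3.83$ (see [GS14]). Duminil-Copin, Manolescu and Tassion [DMT21, Section 6.3] verified for $q\le3$ an inequality between arm exponents that is necessary for their existence. The static theory has since advanced as far as conformal invariance [OAI26], and mixing times have been studied extensively (see for instance [GL20]). Neither settles the question, which concerns the stationary dynamics on very short time intervals. Noise sensitivity is known for the high-temperature Ising model [TV25], whose correlations decay exponentially. To our knowledge, exceptional times had not been obtained for any $q>1$.

### 1.2 Definition of the dynamics

We use the notation of [DMT21]. Fix $q\in[1,4]$ and $p=\sqrt q/(1+\sqrt q)$. Write $\phi$ for the random-cluster measure on $\mathbb Z^2$, and $\Lambda_n(x)=x+[-n,n]^2$.

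Each edge carries a Poisson clock of rate one. When the clock of $e$ rings, $e$ becomes open with probability $p$ if its endpoints are connected off $e$, and with probability $p/(p+q(1-p))$ otherwise.

Coupling from the past builds the stationary chains in all boxes, with free and with wired boundary conditions, from the same variables. The free chains increase with the box and the wired chains decrease. Both limits have marginal $\phi$, so they coincide. We denote this limit by $(\omega_t)$. In a box with free measure $\mu$, the Dirichlet form is
$$\mathcal D(g)=\sum_e\mu\big[\mathrm{Var}(g\mid\omega_f,\ f\ne e)\big].$$

### 1.3 Exceptional times

**Theorem 1.1 (Exceptional times).** *There exists $q_0>1$ such that, for every $q\in[1,q_0]$, almost surely the set of times $t$ at which $\omega_t$ contains an infinite cluster is dense.*

Let $f_n$ be the indicator that $\Lambda_n$ is crossed horizontally, and set $\mathrm C_n(t)=\mathrm{Cov}(f_n(\omega_0),f_n(\omega_t))$.

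**Theorem 1.2 (Decorrelation of crossings).**

1. $\lim_{q\downarrow1}\limsup_n\mathrm C_n(n^{-1/2})=0$.
2. *For $2<q<4$, there exists $\alpha>0$ such that $\liminf_n\mathrm C_n(n^\alpha)>0$.*

We import the convergence of the loops to CLE from the preprint [OAI26], together with the continuity of $\mathrm{CLE}_\kappa$ in $\kappa$. We also use the usual calculus of arm events, with constants uniform in $q$. These inputs are stated in Section 2. The second item of Theorem 1.2 also uses [DM22, LWZ].

### 1.4 Idea of the proof of the main theorem

Sample $\omega\sim\phi$. Colour each cluster *red* with probability $1/q$ and *blue* otherwise, by reading an i.i.d. label at its lexicographically first vertex. Call an edge red if both of its endpoints are red, and let $\eta$ be the set of open red edges. Given the family $\mathcal B$ of blue clusters, $\eta$ is Bernoulli percolation of parameter $p$ on the red edges [CM98]. As in [Ull14], $\mathcal D$ controls the Dirichlet form of this product measure. The difficulty is that $\mathcal B$ contains clusters of all sizes, and could determine the large-scale geometry of $\omega$.

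Let $S$ contain each edge independently with probability $t$. Let $\mathcal F_t$ be generated by $\mathcal B$, $S$ and the restriction of $\eta$ to $S^c$. Let $\eta'$ be obtained from $\eta$ by resampling the red edges of $S$. Write $\mathbb P$ for the joint law.

Let $\pi_4(r)$ be the probability of four alternating arms from an edge to distance $r$, and set $\Pi(r)=r^2\pi_4(r)$. Let $\mathbf P$ be the scaling limit of critical percolation. For a macroscopic event $A$ (see Section 2.2), let $A_n$ be its discrete version at scale $n$.

**Proposition 1.3 (Concentration).** *For every macroscopic event $A$ and $\theta>0$, there exist $q_1>1$ and $K$ with the following property. For $q\in[1,q_1]$, all $n$ large enough (depending on $q$) and all $t\in(0,1]$ with $t\Pi(n)\ge K$,*
$$\mathbb P\big[\,|\mathbb P[\eta\in A_n\mid\mathcal F_t]-\mathbf P[A]|>\theta\,\big]\le\theta .$$

The proof plays the Efron–Stein inequality for the environment against a bound on quenched influences, a scheme used for Voronoi percolation in [AGMT16]. Our environment is not independent. We show that it becomes so in the limit $q\downarrow1$, because it is positively associated and its covariances vanish.

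Let $\mathrm{Arm}(\rho)$ be the event that the endpoints of a given edge lie in two distinct clusters of the ball of radius $\rho$ with that edge removed, both reaching the boundary of the ball. As in [TV23], we control noise through pivotality in two correlated copies.

**Proposition 1.4 (Two copies).** *For $q$ close to $1$, there exists $C=C(q)$ such that, for $t\in(0,1]$ and $\rho\ge Ct^{-3/2}$,*
$$\mathbb P[\eta,\eta'\in\mathrm{Arm}(\rho)]\le C\,t^{-11/8}\rho^{-9/4}.$$

We do not attempt a second moment computation in time, which would need much finer control of $\mathcal B$. Instead we bound a capacity. We freeze a sequence of walls around the origin and join consecutive walls one at a time. Reaching scale $R$ multiplies the density by $R^{1/8+o(1)}$, while the change made at that scale is erased by a noise of intensity $R^{-1/4}$.

**Proposition 1.5 (Capacity).** *For $q$ close to $1$, there exist $r_0$ and $c_0>0$ such that the following holds for every $R$ and every sufficiently large box. If $0\le g\le1$ and $g=1$ on $\{\Lambda_{r_0}\leftrightarrow\partial\Lambda_R\}$, then $\mu[g]+\mathcal D(g)\ge c_0$.*

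**Proof of Theorem 1.1.** Let $\tau$ be the hitting time of $\{\Lambda_{r_0}\leftrightarrow\partial\Lambda_R\}$ by the free chain, and let $g(\omega)=E_\omega[e^{-\tau}]$. Then $\mathcal D(g)+\mu[g^2]=\mu[g]$, so $\mu[g]\ge c_0/2$. The process $(\omega_t)$ dominates the free chain. Hence there exist $T,c>0$, independent of $R$, such that
$$\mathcal T_R=\{t\le T:\Lambda_{r_0}\leftrightarrow\partial\Lambda_R\text{ in }\omega_t\}$$
is non-empty with probability at least $c$.

The closures of the $\mathcal T_R$ are nested compact sets, so they share a point $t^*$ with probability at least $c$. Almost surely there is no infinite cluster just before or just after any ring, so $t^*$ is not a ring time. It therefore belongs to every $\mathcal T_R$, and is exceptional.

By stationarity, every interval contains an exceptional time with positive probability. This event is translation invariant and is a function of i.i.d. variables, so its probability is one. $\square$

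### 1.5 Why $q$ is taken close to $1$

We need the annealed scaling limit to be almost independent on disjoint regions, and we obtain no explicit value of $q_0$. Some restriction on this method is unavoidable. For $q>2$, the number of open edges moves slowly and is correlated with crossings, which gives the second item of Theorem 1.2.

**Question 1.** *Do exceptional times exist for every $q\in[1,2]$?*

### 1.6 Organisation of the paper

Section 2 collects the inputs. Propositions 1.3 and 1.4 are proved in Sections 3 and 4. Section 5 studies the region between two walls, and Section 6 deduces Proposition 1.5. Theorem 1.2 is proved in Section 7.

**Convention regarding constants.** The constants $c,C$ change from line to line. In Sections 2 and 3 they are uniform in $q\in[1,2]$ unless stated otherwise.

## 2 Background

### 2.1 Crossing estimates and arm events

By [DST17], an annulus $\Lambda_{2r}\setminus\Lambda_r$ contains an open circuit with probability at least $c$, whatever the boundary conditions at macroscopic distance. The same holds for dual circuits. The constant is uniform in $q\in[1,2]$; see also the remark closing [DMT21, Section 4]. The following standard consequences inherit this uniformity (see [CDH16] and [DMT21, Section 6.2]).

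1. *Mixing.* Let $A$ depend on the edges of a box or an annulus. Conditioning on the configuration outside an enlargement by a fixed factor changes $\phi[A]$ by at most a constant factor.
2. *Crossing clusters.* The number of clusters crossing an annulus of fixed aspect ratio has uniform exponential tails.
3. *Quasi-multiplicativity* holds for the probabilities $\pi_k(r,R)$ of $k=4$ or $6$ alternating arms.
4. *Extension of arms.* Let $\mathrm{Piv}_Q(b)$ be the event that the quad $Q$ is crossed when the box $b$ is made open, but not when it is made closed. Let $\Lambda_{4r}(x)\subset Q$ with $r$ large, and let $y$ be a configuration outside $\Lambda_{2r}(x)$ such that $\phi[\mathrm{Piv}_Q(\Lambda_r(x))\mid y]\ge\theta$. Then each edge of $\Lambda_{r/6}(x)$ is, with conditional probability at least $c(\theta)\pi_4(r)$, pivotal both for $Q$ and for the horizontal crossing of $\Lambda_{r/3}(x)$.

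Property 4 is Kesten's separation of arms. With conditional probability at least $1-\theta/2$, the crossings of $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ can be taken well separated at their inner ends. They are then glued to four localized arms from the edge.

We also use that three alternating arms in a half-plane have probability at most $C(q)(r/R)^2$ [DMT21, Section 6.3].

### 2.2 The scaling limit

We view $\mathbf P$ as a measure on the compact quad-crossing space of Schramm and Smirnov [SS11]. A *macroscopic event* is a finite Boolean combination of crossings of rectilinear quads. Circuit, arm and pivotal events of fixed rectilinear regions are approximated by such combinations, uniformly in the mesh [GPS13], and we give them the same name. We need three facts.

- *Factorization* [SS11]. The $\sigma$-fields generated by the quads in the open cells of a square grid are independent. Together they generate everything, up to null sets.
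- *Blackness* [SS11, Tsi04]. Let $f=\sum_If_I$ be the Efron–Stein decomposition of $f\in L^2(\mathbf P)$ over sets $I$ of cells. For each $k$, $\sum_{1\le|I|\le k}\|f_I\|^2\to0$ as the grid is refined.
- *Exponents* [SW01, LSW02]. The one-, four- and six-arm exponents are $5/48$, $5/4$ and $35/12$. The half-plane three-arm exponent is $2$.

**Theorem 2.1.** *For every macroscopic event $A$, $\ \lim_{q\downarrow1}\limsup_n|\phi[A_n]-\mathbf P[A]|=0$.*

This combines two facts. First, by [OAI26], the loops of $\phi$ converge to whole-plane $\mathrm{CLE}_\kappa$ with $\kappa=4\pi/\arccos(-\sqrt q/2)$, and $\kappa\to6$ as $q\downarrow1$. Second, $\mathrm{CLE}_\kappa$ is continuous in law in $\kappa$. The statement follows because macroscopic events are continuity events for $\mathrm{CLE}_6$, with law $\mathbf P$ [CN06, GPS13].

We know no reference for the second fact in exactly this form, so we indicate how it follows from [KS16, KS17]. Under uniform crossing estimates, these papers show that exploration trees and loop ensembles are jointly precompact. They also show that limiting branches are driven by the limits of the driving functions, and that the limiting tree determines the limiting loops. In a disc, the branches of $\mathrm{CLE}_\kappa$ are radial $\mathrm{SLE}_\kappa(\kappa-6)$ curves, independent after they separate. Their driving processes are built from a Bessel-type diffusion whose law is continuous in $\kappa>4$. This identifies the limit in a disc, and uniform mixing transfers it to the plane.

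Apply Theorem 2.1 at one large aspect ratio and use quasi-multiplicativity. For $q$ close to $1$ and $R\ge r\ge n_0(q)$, we obtain
$$c(r/R)^{4/3}\le\pi_4(r,R)\le C(r/R)^{6/5},\qquad\pi_6(r,R)\le C(r/R)^{5/2}.\tag{2.1}$$
In particular $\Pi(r)\ge c(q)r^{2/3}$.

Let $\hat X$ be $(t\Pi(r))^{-1}$ times the number of edges of $S\cap\Lambda_{r/6}(x)$ with four alternating arms in $\omega$ to distance $r/6$. Summing over pairs of edges by their dyadic distance $d$ gives, for $t\Pi(r)\ge1$ and $r$ large,
$$\mathbb E\big[\hat X^2\mid\omega\text{ outside }\Lambda_{2r}(x)\big]\le C+C\sum_{d\le r}\frac{\Pi(d)}{\Pi(r)}\le C.\tag{2.2}$$

### 2.3 Product measures

Let $P$ be Bernoulli percolation on a finite set of edges, and let $\hat F(A)$ be the Fourier coefficients of a function $F$. Set
$$D_P(F)=\sum_A|A|\hat F(A)^2=p(1-p)\sum_eP[(\nabla_eF)^2],\qquad V_t(F)=\sum_{A\neq\emptyset}(1-t)^{|A|}\hat F(A)^2 .$$
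Split $1$ as $(1-(1-t)^{|A|})+(1-t)^{|A|}$ and apply Cauchy–Schwarz. This gives
$$|\mathrm{Cov}_P(F,g)|\le\|F\|_2\sqrt{tD_P(g)}+\|g\|_2\sqrt{V_t(F)}.\tag{2.3}$$

Let $P_s$ be the law of $(\omega,\omega')$, where each edge is resampled with probability $s$. Then
$$p(1-p)P_s[\nabla_eF(\omega)\nabla_eF(\omega')]=\sum_{A\ni e}(1-s)^{|A|-1}\hat F(A)^2 .$$
Take any family of blocks $b$ of edges, and treat separately the sets $A$ that meet a block. We get
$$V_t(F)\le\sum_bP[\mathrm{Var}(F\mid\omega\text{ off }b)]+\sum_{e\notin\bigcup b}\int_t^1P_s[\nabla_eF(\omega)\nabla_eF(\omega')]\,ds.\tag{2.4}$$

## 3 Concentration: proof of Proposition 1.3

Suppose that the proposition fails. It then fails along a sequence with $q\to1$ and $t\Pi(n)\to\infty$, in which $n$ may be taken as large as we wish in terms of $q$. For fixed $\varepsilon$, we have $t\Pi(\varepsilon n)\ge\varepsilon^2t\Pi(n)\to\infty$.

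The expected number of blue clusters of diameter at least $\varepsilon n$ that meet a given region of size $n$ is $O_\varepsilon(q-1)$. By Theorem 2.1, we may therefore assume that $\eta$, rescaled by $n$, converges to $\mathbf P$.

Along a subsequence, the conditional law of $\eta$ given $\mathcal F_t$ converges in distribution to a random probability measure $\lambda$ with mean $\mathbf P$. Events that are $\mathbf P$-null are almost surely $\lambda$-null. The conditional probabilities of macroscopic events thus converge jointly to their $\lambda$-probabilities. We must show that $\lambda=\mathbf P$ almost surely.

### 3.1 Independence of the environment

Fix a square grid, and let $\lambda_c$ be the restriction of $\lambda$ to the open cell $c$.

**Lemma 3.1.** *Almost surely $\lambda=\bigotimes_c\lambda_c$, and the random measures $\lambda_c$ are independent.*

**Proof.** Given $\mathcal F_t$, the edges of $\eta$ are independent. So $\lambda$ makes distinct cells independent, and factorization gives the first claim.

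Write $\eta$ as the restriction to the red vertices of an independent Bernoulli percolation $\xi$. Give each edge the value $0$ if it is outside $S$ and closed in $\xi$, the value $1$ if it is in $S$, and the value $2$ otherwise. If $A$ is increasing, then $\mathbb P[\eta\in A_n\mid\mathcal F_t]$ is an increasing function of these independent values and of the set of red vertices. That set is positively associated, by Kahn and Weininger [KW07]. Hence the variables $\lambda(A)$, for $A$ increasing and macroscopic, are positively associated.

If $A$ and $A'$ lie in different cells, then
$$\mathbb E[\lambda(A)\lambda(A')]=\mathbb E[\lambda(A\cap A')]=\mathbf P[A]\,\mathbf P[A'].$$
Associated families that are pairwise uncorrelated are independent, by Newman's theorem [New84]. Finite intersections of crossing events in $c$ determine $\lambda_c$, which proves the second claim. $\square$

### 3.2 Bounded total influence

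For a rectilinear quad $Q$, set
$$a_Q(\varepsilon)=\sum_{x\in\varepsilon\mathbb Z^2}\mathbb E\big[\lambda(\mathrm{Piv}_Q(\Lambda_\varepsilon(x)))^2\big].$$

**Lemma 3.2.** $\sup_ja_Q(8^{-j})<\infty$.

**Proof.** Points within $10\varepsilon$ of $\partial Q$ contribute at most $C(Q)$. Indeed, if such a point is at distance $d$ from the nearest corner or marked point, its box is pivotal with $\mathbf P$-probability at most $C(\varepsilon/d)^2$.

We treat the other points of $Q$ on the lattice, with $r=\varepsilon n$. Let $f$ be the indicator that $\eta$ crosses $nQ$, and set
$$Z_x=\mathbb P[\eta\in\mathrm{Piv}(\Lambda_{4r}(x))\mid\mathcal F_t].$$
Pivotality is monotone in the box. So the term of $a_Q(\varepsilon)$ at $x$ is at most the limit of $\mathbb E[Z_x\mathbf 1_{\eta\in\mathrm{Piv}(\Lambda_r(x))}]$.

Let $\mathcal N$ be the event that no blue cluster of diameter at least $r$ meets $nQ$. It is $\mathcal F_t$-measurable, and its probability tends to $1$. On $\mathcal N$, the pivotal events above are the same for $\eta$ and for $\omega$. Moreover, $Z_x$ equals on $\mathcal N$ a variable $\tilde Z_x\in[0,1]$ that depends only on $\omega$, $S$ and the labels outside $\Lambda_{2r}(x)$.

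Let $w_x$ be the indicator of the horizontal crossing of $\Lambda_{r/3}(x)$. Let $X_x$ be $(t\Pi(r))^{-1}$ times the number of edges of $S\cap\Lambda_{r/6}(x)$ that are pivotal in $\omega$ for both $nQ$ and $w_x$. Condition on the outside of $\Lambda_{2r}(x)$, and apply Property 4 when the conditional probability of pivotality is at least $\theta$. This gives
$$\mathbb E\big[\tilde Z_x\mathbf 1_{\mathrm{Piv}(\Lambda_r(x))}\big]\le\theta\,\mathbb E\big[\tilde Z_x\mathbf 1_{\mathrm{Piv}(\Lambda_{4r}(x))}\big]+C(\theta)\,\mathbb E[\tilde Z_xX_x].\tag{3.1}$$
The first expectation on the right is $\mathbb E[Z_x^2]+o(1)$. By (2.2), the second is $\mathbb E[\mathbf 1_{\mathcal N}Z_xX_x]+o(1)$.

Introduce the test functions
$$T_x=\frac1{t\Pi(r)}\sum_{e\in S\cap\Lambda_{r/6}(x),\ e\text{ red}}(\eta_e-p)\,\nabla_ew_x(\eta).$$
Given $\mathcal F_t$, they are centred and independent. On $\mathcal N$, an edge counted by $X_x$ is red and is pivotal in $\eta$ for both events. Hence
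$$p(1-p)\,\mathbb E[X_x\mid\mathcal F_t]\le\mathbb E[fT_x\mid\mathcal F_t]\quad\text{on }\mathcal N .$$
Also $|T_x|\le\hat X$. Cauchy–Schwarz and (2.2) now give
$$\sum_x\mathbb E[\mathbf 1_{\mathcal N}Z_xX_x]\le C\,\mathbb E\Big[f\,\mathbf 1_{\mathcal N}\sum_xZ_xT_x\Big]\le C\Big(\sum_x\mathbb E[\tilde Z_x^2T_x^2]\Big)^{1/2}\le C\Big(\sum_x\mathbb E[\tilde Z_x^2]\Big)^{1/2}.$$

Each box $\Lambda_{4\varepsilon}(x)$ lies in $\Lambda_{8\varepsilon}(x')$ for a nearest point $x'\in8\varepsilon\mathbb Z^2$, and each $x'$ is used at most $81$ times. Sum (3.1) over $x$, take $\theta=1/162$ and pass to the limit. We find
$$a_Q(\varepsilon)\le C(Q)+\tfrac12a_Q(8\varepsilon)+C\sqrt{a_Q(8\varepsilon)} .$$
This recursion has bounded solutions. $\square$

### 3.3 Conclusion

Let $f$ be a Boolean function of the crossings of $Q_1,\dots,Q_k$, and let $h=\lambda(f)$. Use the grid of mesh $\varepsilon=8^{-j}$. By Lemma 3.1, $h$ is a function of the independent variables $\lambda_c$, and its Efron–Stein components are $h_I=\lambda(f_I)$. By Jensen's inequality, $\|h_I\|\le\|f_I\|$.

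Let $b=\Lambda_\varepsilon(x)$ contain the cell $c$, and let $f^b$ be $f$ evaluated with $b$ closed. Then $\lambda(f^b)$ does not depend on $\lambda_c$, and
$$|h-\lambda(f^b)|\le\sum_i\lambda(\mathrm{Piv}_{Q_i}(b)).$$
By Lemma 3.2,
$$\sum_I|I|\,\|h_I\|^2=\sum_c\mathbb E\big[\mathrm{Var}(h\mid\lambda_{c'},\,c'\ne c)\big]\le C(f),$$
uniformly in $j$. For every $m$, therefore,
$$\mathrm{Var}(h)\le C(f)/m+\sum_{1\le|I|\le m}\|f_I\|^2 .$$
Let $j\to\infty$, using blackness, and then $m\to\infty$. We get $h=\mathbf P[f]$ almost surely, which is the desired contradiction. $\square$

## 4 Two copies: proof of Proposition 1.4

Fix a large $M$. Consider the event that two distinct clusters cross $\Lambda_{M/4}\setminus\Lambda_4$. Its $\mathbf P$-probability is $M^{-5/4+o(1)}$. Apply Proposition 1.3 to it with $\theta=M^{-3}$, obtaining $K$.

Let $L$ be the smallest integer, above the thresholds depending on $q$, such that $t\Pi(n)\ge K$ for all $n\ge L$. By minimality and (2.1), $t\Pi(L)\le C(q)$ and $L\le C(q)t^{-3/2}$.

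Centre all boxes at the given edge. For $r_i=LM^i$, set
$$A_i=\Lambda_{r_{i+1}/4}\setminus\Lambda_{4r_i},\qquad\hat A_i=\Lambda_{r_{i+1}/2}\setminus\Lambda_{2r_i}.$$
If $\eta,\eta'\in\mathrm{Arm}(\rho)$, then $\omega$ has four alternating arms to distance $L/2$. In addition, one of the following holds for each $i$ with $r_{i+1}\le\rho$.

(a) Both copies have two distinct crossing clusters of $A_i$, when they are defined by treating as red every cluster not contained in $\hat A_i$.

(b) Three distinct clusters of $\omega$ cross $A_i$.

(c) Some blue cluster meets $A_i$ and leaves $\hat A_i$, but does not cross $A_i$.

Indeed, (a) holds unless a blue cluster meets $A_i$ and leaves $\hat A_i$. If that cluster crosses $A_i$, it does so alongside the two red clusters, which gives (b).

Events (a) and (b) depend only on the variables in $\hat A_i$. The two copies are independent given $\mathcal F_t$, so Proposition 1.3 bounds the probability of (a) by $M^{-5/2+o(1)}+C(M)(q-1)$. By (2.1), (b) has probability at most $CM^{-5/2}$.

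Let $Y_i$ count the clusters of $\omega\cap\hat A_i$ that cross one of the two annuli forming $\hat A_i\setminus A_i$. A cluster as in (c) has its innermost or its outermost point in $A_i$, so it serves at most two indices. Given $\omega$, the probability that (c) holds for all $i$ in a set $I$ is thus at most $\prod_{i\in I}\sqrt{q-1}\,Y_i$. The clusters involved lie in no $\hat A_j$, so their colours are independent of the events (a).

Sum over the choice of (a), (b) or (c) at each index, and use mixing. Each index contributes a factor of at most
$$C\big(M^{-5/2+o(1)}+C(M)\sqrt{q-1}\big).$$
This is below $M^{-9/4}$ when $M$ is large and $q$ is then taken close to $1$. Hence
$$\mathbb P[\eta,\eta'\in\mathrm{Arm}(\rho)]\le C\pi_4(L)(L/\rho)^{9/4}=C\,\Pi(L)L^{1/4}\rho^{-9/4}\le C(q)\,t^{-11/8}\rho^{-9/4}.\qquad\square$$

## 5 Crossing one gap

### 5.1 Walls and gaps

Let $E_i$ be the event that there is an open circuit in $\Lambda_{2M^i}\setminus\Lambda_{M^i}$ and an open crossing of $U_i=\Lambda_{2M^{i+1}}\setminus\Lambda_{M^i}$. Since $5/48<1/9$, we may fix a large power of two $M$ such that the corresponding macroscopic event has $\mathbf P$-probability at least $2M^{-1/9}$. From now on, constants may depend on $M$.

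Call an index $i$ *good* if one cluster contains open circuits around the origin in both $\Lambda_{2M^i}\setminus\Lambda_{M^i}$ and $\Lambda_{M^i}\setminus\Lambda_{M^i/2}$. Let $\Gamma_i^+$ be the innermost circuit in the first annulus and $\Gamma_i^-$ the outermost circuit in the second. These circuits, with the configuration between them, form the *wall* at $i$. Whether $i$ is good is determined by its wall. Each index is good with probability at least $c$, given the status of the others.

Set $i_m=\sum_{j\le m}\lfloor\sqrt j\rfloor$. The $m$-th *window* consists of the $w_m=\lfloor m^{1/4}\rfloor$ indices starting from $i_m$. In this section $m$ is large, and
$$R=R_m=M^{i_m},\qquad\mathcal I=[i_m-1,\ i_{m+1}+w_{m+1}],\qquad\ell=\ell_m=|\mathcal I|\sim\sqrt m .$$
Since $\log R$ is of order $m^{3/2}$, we have $e^{\ell^2}=R^{o(1)}$.

Fix $u$ in window $m$ and $u'$ in window $m+1$, and let $W$ be the event that both are good. On $W$, the *gap* is the set of edges strictly between $\Gamma_u^+$ and $\Gamma_{u'}^-$. Given everything outside the gap, its law is the random-cluster measure with each of the two circuits wired. Define
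$$E=\{\Gamma_u^+\leftrightarrow\Gamma_{u'}^-\},\qquad I=\{u'\text{ is the first good index of its window}\}.$$
On $W$, both events are determined by the gap.

Let $J$ be the integer with $2^J\le\ell^{1/8}<2^{J+1}$. Set $r_{i,j}=2^{-j}M^i/64$ and $\hat U_i=\Lambda_{4M^{i+1}}\setminus\Lambda_{M^i/2}$. Let $\mathcal Q$ be the family of annuli $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ with $i\in\mathcal I$, $r=r_{i,J}/8$ and $x\in r\mathbb Z^2\cap\hat U_i$.

A cluster of the gap that touches neither circuit is *large* if it crosses an annulus of $\mathcal Q$, and *small* otherwise. Let $N$ count the large clusters together with the one or two clusters containing the circuits. Since $|\mathcal Q|\le C\ell^{5/4}$, Properties 1 and 2 and Hölder's inequality give
$$\phi[W,\ N>\ell^2]\le e^{-c\ell^2}.\tag{5.1}$$
Set $E'=E\cap\{N\le\ell^2\}$ and $I'=I\cap\{N\le\ell^2\}$.

Let $\mathcal G$ be generated by the configuration outside the gap and by the *small* blue clusters of the gap. Let $P$ be Bernoulli percolation on the edges of the gap that touch none of these clusters. Given $\mathcal G$, these edges have density $q^N/P[q^N]$ with respect to $P$.

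Let $\mathcal R$ be the event that all clusters counted by $N$ are red. Then
$$\mathbb P[\mathcal R\mid\mathcal G]=1/P[q^N],\quad\text{and the law given $\mathcal G$ and $\mathcal R$ is }P.\tag{5.2}$$

### 5.2 The cost of crossing

Let $H\in\mathcal G$ be the event that $W$ holds and
$$\mathbb P[E'\mid\mathcal G]\ge M^{-\ell/8},\qquad\mathbb P[I'\mid\mathcal G]\ge M^{-\ell},\qquad\mathbb P[N\le\ell^2\mid\mathcal G]\ge\tfrac12 .$$

**Lemma 5.1.** *For $q$ close to $1$ and $m$ large, $\mathbb P[(W\cap I)\setminus(H\cap I')]\le\exp(-\ell^{1/10})$.*

**Proof.** We have $\mathbb P\big[W\cap I'\cap\{\mathbb P[I'\mid\mathcal G]<M^{-\ell}\}\big]\le M^{-\ell}$. By (5.1) and Markov's inequality, it then suffices to bound the probability of
$$H_0=W\cap\{\mathbb P[E\mid\mathcal G]<2M^{-\ell/8}\}.$$
Blue clusters may block the gap completely. We remove the obstacles by recolouring, which changes neither $\omega$ nor $\mathcal G$.

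*Step 1: choosing a resolution at each scale.* For a family $\mathcal C$ of clusters, let $P^{\mathcal C}$ be Bernoulli percolation on $\mathbb Z^2$ with their vertices removed. Let $\mathcal B_r$ be the family of blue clusters of diameter at most $r$.

Say that level $0$ *succeeds* at $i$ if $P^{\mathcal B_{r_{i,0}}}[E_i]\ge M^{-1/9}$.

For $j\ge1$ and $r=r_{i,j}$, call $x\in r\mathbb Z^2\cap U_i$ *bad* if $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ contains a circuit with $P^{\mathcal B_r}$-probability less than $c_1$. Here $c_1$ is half the $\mathbf P$-probability of that event. Level $j$ succeeds if no $*$-connected set of bad points has diameter at least $M^i/8$. In that case the circuits around the remaining points realise $E_i$, and Harris' inequality gives $P^{\mathcal B_r}[E_i]\ge\exp(-C4^j)$.

Let $j_i$ be the first level that succeeds. It depends only on the variables in $\hat U_i$. Apply Proposition 1.3 with $t=1$, and note that removing fewer clusters only helps. For $q$ close to $1$, level $0$ fails, and a given point is bad, with arbitrarily small probability.

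Fix $\theta'>0$. Mixing and a Peierls argument show that, for $q$ close enough to $1$ and $0\le j\le J$,
$$\mathbb P[j_i>j\mid j_{i-3},j_{i-6},\dots]\le\theta'e^{-2^j}.$$

Call a sequence $\mathbf j=(j_i)_{i\in\mathcal I}$ *admissible* if all $j_i\le J$ and $\sum_{i:j_i\ge1}4^{j_i}\le\theta\ell$. Take $\theta'$ small in terms of $\theta$. Since $4^J\le\ell^{1/4}$, Azuma's inequality on each residue class modulo $3$ shows that our sequence is admissible, except with probability
$$\ell e^{-\ell^{1/8}/2}+3e^{-c(\theta)\sqrt\ell}.\tag{5.3}$$

*Step 2: recolouring.* For an admissible $\mathbf j$, let $N_{\mathbf j}$ count the clusters that, for some $i$, meet $\hat U_i$ and have diameter greater than $r_{i,j_i}$. None of them is a small cluster of the gap. Painting them red therefore leaves $H_0$ unchanged. Given $\omega$, the resulting colouring has density at most $q^{N_{\mathbf j}}$ with respect to the original one.

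If $\mathbf j$ is the sequence of Step 1, Harris' inequality shows that the new colouring belongs to
$$F=\Big\{P^{\mathcal B}\Big[\bigcap_{i\in\mathcal I}E_i\Big]\ge M^{-\ell/9}e^{-C\theta\ell}\Big\}.$$
On $\bigcap_iE_i$, an open path joins the two circuits through the gap. Given $\mathcal B$ and the outside of the gap, the red edges of the gap are still independent. Thus
$$M^{-\ell/9}e^{-C\theta\ell}\,\mathbb P[H_0\cap F]\le\mathbb P[H_0\cap E]\le2M^{-\ell/8},$$
and $\mathbb P[H_0\cap F]\le M^{-\ell/100}$ for $\theta$ small.

The number of admissible sequences is $e^{o_\theta(1)\ell}$. As for (5.1), $\phi[q^{2N_{\mathbf j}}]\le e^{C(q-1)\ell}$ for each of them. So, up to the error (5.3),
$$\mathbb P[H_0]\le\sum_{\mathbf j}\mathbb E\big[q^{N_{\mathbf j}}\mathbf 1_{H_0\cap F}\big]\le e^{o_\theta(1)\ell+C(q-1)\ell}M^{-\ell/200}.$$
Choosing $\theta$ small, and then $q$ close to $1$, makes this exponentially small in $\ell$. $\square$

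From now on $q$ is fixed, and constants may depend on it.

### 5.3 Noise sensitivity in the gap

**Lemma 5.2.** *Let $t=R^{-1/4}$, and let $F$ be either $q^N\mathbf 1_{E'}$ or $q^N\mathbf 1_{I'}$. Then $\mathbb E[\mathbf 1_{W\cap\mathcal R}V_t(F)]\le R^{-c}$ for $m$ large, where $V_t$ is computed under $P$.*

**Proof.** Note that $\|F\|_\infty=R^{o(1)}$. All squares that define $N$ and $I$ have their sides on a grid of mesh $\varepsilon=r_{i_m-1,J}/8=R^{1-o(1)}$. Only $R^{o(1)}$ lines of this grid meet the gap.

Let $b$ be the set of edges of $P$ in a box $\Lambda_s(x)$, and suppose that $F$ can be changed by modifying $b$. Let $s<s'\le\varepsilon/10$. A *long path* is an open path from $\Lambda_s(x)$ to $\partial\Lambda_{s'}(x)$. We claim the following.

(i) There is a long path.

(ii) If $\Lambda_{s'}(x)$ meets no grid line, there are two long paths that are not connected in $\Lambda_{s'}(x)$ off $b$. If $N$ or $E$ changes, they are not connected off $b$ in the union of the gap and its two circuits.

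(iii) If $x$ lies on a grid line and $\Lambda_{s'}(x)$ meets no other line, there are four alternating arms, or three alternating arms in a half-plane, from distance $s$ to distance $s'$.

To see this for $N$ and $E$, remove $b$ and consider the clusters that touch it. Those containing no long path have diameter less than $\varepsilon$ and do not contain a circuit $\Gamma$, so they cannot change $N$ or $E$ on their own. If only one cluster contains a long path, $E$ cannot change. In that case $N$ changes only if this cluster newly reaches across a grid line. It must then lie on one side of the line, and its boundary supplies two dual arms in that half-plane.

For $I$, the block must be pivotal for a circuit in an annulus bounded by grid lines, or for the connection between two such circuits. This gives four arms, or three arms in a half-plane when $x$ is on the boundary of the annulus. The claims follow.

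Take powers of two
$$s_0\asymp R^{1-10^{-4}},\qquad s_1\asymp R^{1-10^{-3}},\qquad\rho\asymp R^{1-10^{-2}}.$$
We apply (2.4) with three kinds of blocks. By (5.2), averages of $P$-probabilities on $\mathcal R$ are bounded by $\phi$-probabilities.

*Boxes of radius $s_0$ at grid vertices.* There are $R^{o(1)}$ of them. By (i), each can change $F$ with probability at most $(s_0/\varepsilon)^c\le R^{-c'}$.

*Boxes of radius $s_1$ along grid lines,* at distance at least $s_0/2$ from the vertices. By (iii) and (2.1), their total contribution is at most
$$R^{o(1)}(R/s_1)(s_1/s_0)^{6/5}\le R^{-c}.$$

*Boxes $\Lambda_{2\rho}(x)$ with $x\in\rho\mathbb Z^2$ that meet one of the two circuits $\Gamma$,* at distance at least $s_1/4$ from the grid lines. Here only $N$ and $E$ can change. By (ii), there is a path to distance $s_1/8$, on the gap side of $\Gamma$, which is not connected to $\Gamma$ off $b$.

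By the extremality of $\Gamma$, there is also a dual path on the wall side, running from the box to the square at the centre of the wall. That square lies on grid lines, so the dual path reaches distance $s_1/8$ as well. The circuit $\Gamma$ crosses both sectors between these two paths. In each sector, a further dual arm separates it from the open path. This makes six alternating arms. By (2.1), the total contribution is at most
$$R^{o(1)}(R/\rho)^2(\rho/s_1)^{5/2}\le R^{-c}.$$

Every remaining edge $e$ is at distance at least $\rho$ from the circuits and the grid lines. By (ii), $\nabla_eF\ne0$ implies $\mathrm{Arm}(\rho)$ at $e$. On $\mathcal R$, the edges of $P$ are exactly the red edges of the gap. Proposition 1.4 therefore bounds the last term of (2.4), on average, by
$$R^{2+o(1)}\rho^{-9/4}\int_t^1s^{-11/8}\,ds\le R^{2+\frac3{32}-\frac94\cdot\frac{99}{100}+o(1)}\le R^{-c}.\qquad\square$$

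## 6 Positive capacity: proof of Proposition 1.5

Fix $m_0$ large, and then $m_1$ arbitrarily large. Lemmas 5.1 and 5.2 for $m\le m_1$ involve finitely many edges. In a large enough box they thus hold, up to a factor $2$, with $\mu$ in place of $\phi$. We keep the notation $\mathbb P$ for the coloured measure.

In each window from $m_0$ to $m_1$, select the first good index. This defines walls, and gaps numbered $m_0\le m<m_1$. We add the subscript $m$ to the objects of Section 5. Let $\Omega$ be the event that every window has a good index and that $H_m\cap I'_m$ holds for every gap. For $m_0$ large, Lemma 5.1 gives
$$\mathbb P[\Omega^c]\le\sum_{m\ge m_0}\Big((1-c)^{w_m}+2w_mw_{m+1}e^{-\ell_m^{1/10}}\Big)\le\tfrac12 .$$

Condition on $\Omega$, on everything outside the gaps, and on the small blue clusters of all the gaps. The gaps are then independent, and gap $m$ has law $\mathbb P[\,\cdot\mid\mathcal G_m,I_m']$. Let $\nu_m$ be obtained from $\mathbb P[\,\cdot\mid\Omega]$ by resampling each gap $j<m$ from $\mathbb P[\,\cdot\mid\mathcal G_j,E_j']$.

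The measure $\nu_{m_0}$ has density at most $2$. Under $\nu_{m_1}$, all the walls are connected to each other, and each wall connects its own two circuits. So $\nu_{m_1}[g]=1$, provided that $r_0=2M^{i_{m_0}+w_{m_0}}$ and $m_1$ is large in terms of the radius in the statement.

**The density of $\nu_m$.** For a given selection of indices, each resampled gap multiplies the density by at most $M^{\ell_j/8}$. The selected indices beyond window $m$ can still be read from the configuration. Those up to window $m$ take at most $\prod_{j\le m}w_j$ values. Hence the law of the configuration, and of the colours of the small clusters in gap $m$, has density at most
$$2\prod_{j\le m}w_j\prod_{j<m}M^{\ell_j/8}=R_m^{1/8+o(1)}.\tag{6.1}$$

**One step.** Fix $m$ and a pair $(u,u')$. Let $t=R_m^{-1/4}$, let $A$ be $E'$ or $I'$, and set $F_A=q^N\mathbf 1_A$. Then
$$\mathbb E[g\mid\mathcal G,A]=P[F_Ag]/P[F_A].$$
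On $H$, we have $P[F_A]\ge\mathbb P[A\mid\mathcal G]\ge M^{-\ell}$. Use (2.3) to compare both conditional expectations with $P[g]$. On $H$, this gives
$$\big|\mathbb E[g\mid\mathcal G,E']-\mathbb E[g\mid\mathcal G,I']\big|\le R_m^{o(1)}\Big(\sqrt{tD_P(g)}+\sqrt{V_t(F_{E'})}+\sqrt{V_t(F_{I'})}\Big).\tag{6.2}$$

On $H$ we also have $P[q^N]\le2q^{\ell^2}=R_m^{o(1)}$. By (5.2), every $\mathcal G$-measurable $Y\ge0$ therefore satisfies
$$\mathbb E[\mathbf 1_HY]\le R_m^{o(1)}\,\mathbb E[\mathbf 1_{W\cap\mathcal R}Y].\tag{6.3}$$
By (5.2) again and finite energy,
$$\mathbb E[\mathbf 1_{W\cap\mathcal R}D_P(g)]\le\sum_e\mu[(\nabla_eg)^2]\le C\,\mathcal D(g).$$

We now average (6.2) under $\nu_m$ and sum over the $R_m^{o(1)}$ pairs $(u,u')$. For the first term, use Cauchy–Schwarz, (6.1) and (6.3).

The other two terms depend only on the circuits bounding gap $m$ and on its small blue clusters. The earlier resamplings have not altered these, so their law has density at most $2$. Thus (6.3) and Lemma 5.2 apply without the factor (6.1). We obtain
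$$|\nu_{m+1}[g]-\nu_m[g]|\le R_m^{-1/16+o(1)}\sqrt{\mathcal D(g)}+R_m^{-c}.$$

These bounds are summable in $m$. For $m_0$ large,
$$1=\nu_{m_1}[g]\le2\mu[g]+\tfrac14\sqrt{\mathcal D(g)}+\tfrac14 ,$$
which proves the proposition. $\square$

## 7 Decorrelation of crossings: proof of Theorem 1.2

We work with the free chain in a large box, with semigroup $(P_t)$, and let the box grow at the end. Write $\bar f$ for $f_n$ minus its mean.

**First item.** Let $g$ be the spectral projection of $\bar f$ on eigenvalues at most $n^{11/20}$, and let $s=n^{-3/5}$. The Fourier expansion given $\mathcal B$ shows that
$$\|g-\mathbb E[g\mid\mathcal F_s]\|^2\le Cs\,\mathcal D(g)\le Cn^{-1/20}\|g\|^2 .$$
Since $\|g\|^2=\langle\bar f,g\rangle$, it follows that
$$\|g\|\le\|\mathbb E[\bar f\mid\mathcal F_s]\|+Cn^{-1/40}.$$
We have $s\Pi(n)\to\infty$, and $f_n(\omega)=f_n(\eta)$ except with probability $O(q-1)$. By Proposition 1.3, the right-hand side vanishes as $n\to\infty$ and then $q\downarrow1$. Finally, $\mathrm C_n(n^{-1/2})\le\|g\|^2+\exp(-n^{1/20})$.

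**Second item.** We use the test function of Li and Sokal [LS89]. The effect is consistent with the simulations of [DGS07].

Let $\Delta$ be the mixing rate of [DM22]. By that paper, $\Delta$ is quasi-multiplicative, and
$$\mathrm{Cov}(\omega_e,\omega_{e'})\le C\Delta(|e-e'|)^2,\qquad\mathrm{Cov}(\omega_e,f_n)\ge c\Delta(n)\quad\text{for }e\in\Lambda_{n/2}.$$
By [LWZ] and [OAI26], $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $r/R\to0$, with $\iota=3\kappa/8-1$. For $q>2$, we have $\iota<1$.

Let $X$ be the centred number of open edges in $\Lambda_{n/2}$. Then
$$\langle\bar f,X\rangle\ge cn^2\Delta(n),\qquad\|X\|^2\le Cn^2\sum_{r\le n}r\Delta(r)^2\le Cn^4\Delta(n)^2 .$$
Take $t=n^\alpha$ with $0<\alpha<2-2\iota$. Then
$$\|X-P_{t/2}X\|^2\le t\,\mathcal D(X)\le Ctn^2=o(n^4\Delta(n)^2).$$
Therefore
$$\mathrm C_n(t)=\|P_{t/2}\bar f\|^2\ge\frac{\langle\bar f,P_{t/2}X\rangle^2}{\|X\|^2}\ge c.\qquad\square$$
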